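# Ancient flows by powers of the Gauss curvature: sharp thresholds for bounded width and classification of pancakes and sausages

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study compact convex ancient solutions to the $\alpha$-Gauss curvature flow in $\mathbb R^{n+1}$ for every $\alpha>\frac1{n+2}$. A cylinder $\Omega\times\mathbb R^k$ with bounded convex cross-section is swept out by such a solution if and only if $\alpha>\frac1{k+1}$. If in addition $\alpha<\frac12$, it is swept out by infinitely many. We also classify the solutions with $O(m)\times O(k)$ symmetry, $m+k=n+1$: besides the sphere there are exactly two, up to scaling. In particular, the ancient pancake and the ancient sausage exist and are unique in all dimensions and for all these powers. Below the threshold they fill the whole space, with growth exponents given by a nonlinear eigenvalue problem.

## 1. Introduction

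Firey [Fi] proposed the motion of a convex surface by its Gauss curvature as a model for the erosion of stones. More generally, convex hypersurfaces $\Sigma_t=\partial\mathcal K_t\subset\mathbb R^{n+1}$ solve the *$\alpha$-Gauss curvature flow* if
$$X_t=-K^\alpha\nu ,$$
where $K$ is the Gauss curvature and $\nu$ the outer unit normal. For $\alpha>\frac1{n+2}$ the future of a smooth closed strictly convex solution is known: it shrinks to a round point. This was proved by Brendle–Choi–Daskalopoulos [BCD], after work of Chow [C1], Andrews [A2, A3], Guan–Ni [GN] and Andrews–Guan–Ni [AGN].

This paper concerns the past. By an *ancient solution* we mean a compact convex viscosity solution defined for $t<0$ and extinct at $t=0$. It *sweeps out* the region $\bigcup_t\operatorname{int}\mathcal K_t$, and it is *entire* if this region is $\mathbb R^{n+1}$.

For $n=\alpha=1$, Daskalopoulos–Hamilton–Sesum [DHS] showed that the only ancient solutions are the circle and the paperclip, which lies in a strip; see also Wang [W]. For curves with $\frac12<\alpha<1$, the paperclip was constructed in [BC+] and the classification was obtained there for $\alpha>\frac23$. Chen [Ch] proved that entire ancient curves with $\alpha>\frac12$ are circles. At the power $\alpha=\frac1{n+2}$, all ancient solutions are ellipsoids, by Loftin–Tsui [LT].

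In higher dimensions, the known non-round examples with $\alpha>\frac1{n+2}$ are modelled on the translators of Urbas [U], which lie over bounded domains when $\alpha>\frac12$. Choi–Choi–Daskalopoulos [CCD] proved existence and uniqueness in cylinders $\Omega\times\mathbb R$ for $\alpha=1$ and $\partial\Omega\in C^{1,1}$. Recently Choi–Choi–Noh [CCN] constructed two kinds of solutions in $\mathbb R^3$ with $\mathbb Z_2\times O(2)$ symmetry. One is a *pancake* with flat sides in a slab, for $\alpha=1$. The other is a *sausage* in a round cylinder, for $\alpha>\frac12$. For mean curvature flow, the analogous solutions are unique, by Bourni–Langford–Tinaglia [BLT] and Angenent–Daskalopoulos–Sesum [ADS].

When $\alpha\le\frac12$ there are no translators over bounded domains, and Jian–Wang [JW] showed that translators are entire graphs if $\alpha<\frac1{n+1}$. The range $\frac1{n+2}<\alpha\le\frac12$ contains Chow's flow by $K^{1/n}$ for every $n\ge2$, and it is our main concern. We determine for which powers ancient solutions of bounded width exist, and we classify the symmetric ancient solutions for all $\alpha>\frac1{n+2}$.

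### 1.1. Main theorems

Throughout, $\alpha>\frac1{n+2}$ and $\mathbb R^{n+1}=\mathbb R^m\times\mathbb R^k$ with $m,k\ge1$. The first theorem assumes no symmetry.

**Theorem 1.1** (bounded width). *Let $\Omega\subset\mathbb R^m$ be a nonempty bounded open convex set.*

*(a) If $\alpha\le\frac1{k+1}$, no ancient solution is contained in $\overline\Omega\times\mathbb R^k$. If $\alpha\le\frac1{n+1}$, every ancient solution is entire.*

*(b) If $\alpha>\frac1{k+1}$, then $\Omega\times\mathbb R^k$ is swept out by an $O(k)$-invariant ancient solution.*

*(c) If $\frac1{k+1}<\alpha<\frac12$, then $\Omega\times\mathbb R^k$ is swept out by infinitely many pairwise non-congruent ancient solutions.*

Thus ancient solutions of bounded width exist exactly when $\alpha>\frac1{n+1}$. By (c), for $\alpha<\frac12$ there is no uniqueness theorem like that of [CCD].

We call a body *invariant* if it is preserved by $O(m)\times O(k)$. Its *displacements* $a$ and $l$ are the radii of its projections to $\mathbb R^m$ and $\mathbb R^k$.

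**Theorem 1.2** (classification). *An invariant ancient solution is a shrinking ball, or satisfies $l/a\to\infty$, or satisfies $l/a\to0$ as $t\to-\infty$. Each of the last two alternatives holds for exactly one solution, up to parabolic dilation.*

Let $\mathcal O_{m,k}$ be the solution with $l/a\to\infty$. The other one is $\mathcal O_{k,m}$ with the factors exchanged. The pancake is $\mathcal O_{1,n}$ and the sausage is $\mathcal O_{n,1}$. We write $\operatorname{diag}(a,l)$ for the map $(y,z)\mapsto(ay,lz)$.

**Theorem 1.3** (shape). *There are exponents $0\le\beta_1<\beta_2$ and a convex body $S$ such that $\mathcal O_{m,k}$ satisfies*
$$a(t)=|t|^{\beta_1+o(1)},\qquad l(t)=|t|^{\beta_2+o(1)},\qquad \operatorname{diag}(a(t),l(t))^{-1}\mathcal K_t\to S\qquad(t\to-\infty).$$

*(a) If $\alpha\ge\frac1{k+1}$, then $\beta_1=0$, $\beta_2=\frac1{1+(k-1)\alpha}$, and $S$ is the product of two unit balls.*

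*(b) If $\alpha<\frac1{k+1}$, then $\beta_1>0$. The exponents and $S$ are determined by (5.9) and (5.10) below.*

*(c) The solution is entire if $\alpha\le\frac1{k+1}$, and otherwise it sweeps out a round cylinder. It is smooth and strictly convex if $\alpha\le\frac1k$. If $\alpha>\frac1k$, then $\Sigma_t$ contains an open piece of the boundary of the cylinder for all sufficiently negative $t$.*

In $\mathbb R^3$ this gives the following picture.

| | entire | bounded width, strictly convex | touches the slab or cylinder |
|---|---|---|---|
| pancake | $\frac14<\alpha\le\frac13$ | $\frac13<\alpha\le\frac12$ | $\alpha>\frac12$ |
| sausage | $\frac14<\alpha\le\frac12$ | $\frac12<\alpha\le1$ | $\alpha>1$ |

In particular, non-round entire ancient solutions exist in every dimension for every $\alpha\in(\frac1{n+2},\frac12]$. We do not classify the solutions without symmetry. For $\alpha>\frac1{n+1}$ we also do not decide whether other regions, such as half-spaces, can be swept out.

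### 1.2. Outline of the paper

Section 2 collects known facts. Section 3 estimates the lifetime and the displacement of a body with arbitrary eccentricity. In Section 4 we sum these estimates over geometric sequences of times, in the spirit of [W], and prove Theorem 1.1. In Section 5 we identify the blow-down of a symmetric solution. The key step is a Liouville theorem for a singular limit equation. In Section 6 we turn uniqueness of the blow-down into uniqueness of the solution by counting intersections. This step needs no rate of convergence.

## 2. Preliminaries

We put
$$\sigma=(n+2)\alpha-1>0,\qquad \gamma=\frac\sigma\alpha=n+2-\frac1\alpha,\qquad \kappa=\frac1{1+n\alpha}.$$
Note that $\alpha>\frac1{k+1}$ is equivalent to $\gamma>m$. We write $B^d_r$ for the closed centred ball in $\mathbb R^d$ and $|\mathcal K|$ for volume. Two quantities satisfy $\asymp$ if their ratio lies between positive constants.

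Let $h$ be the support function and $f=\det(\nabla^2h+h\,g_{S^n})=1/K$. A smooth strictly convex solution satisfies $h_t=-f^{-\alpha}$ on $S^n$.

**Proposition 2.1** ([C1], [A3, Theorem 15]; see also [CCN, Section 2]). *Every convex body $\mathcal K$ is the initial value of a unique viscosity solution, which shrinks to a point after a finite lifetime $T(\mathcal K)$. The flow preserves inclusions, and it preserves smooth strict convexity. The solution and its lifetime depend continuously on $\mathcal K$ in the Hausdorff distance.*

So every solution is a limit, from inside and from outside, of smooth strictly convex solutions with the same symmetries. Barrier arguments and integral estimates are understood to be carried out on these approximations. We place the extinction time at $t=0$, so that $T(\mathcal K_t)=|t|$. The parabolic dilations of a solution are $\mathcal K^\lambda_t=\lambda\mathcal K_{t/\lambda^{1/\kappa}}$, and $T(\lambda\mathcal K)=\lambda^{1/\kappa}T(\mathcal K)$.

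For a solution starting at time $t_0$, Chow's Harnack inequality [C2] says that $h(x,\cdot)$ is a concave function of $(t-t_0)^\kappa$. With the origin at the extinction point, this gives
$$\mathcal K_{t'}\subset\frac{t'}{\kappa t}\,\mathcal K_t\qquad(t_0\le t'\le t<0).\tag{2.1}$$
For an ancient solution $h$ is concave in $t$, and so $-h_t\le h/|t|$.

If $A$ is an invertible linear map, the transformation law of the Gauss curvature shows that $A^{-1}\mathcal K_t$ moves with normal speed
$$|\det A|^{-2\alpha}\,|A^{-T}\nu|^{-\sigma}K^\alpha .\tag{2.2}$$

**Lemma 2.2** (local comparison). *Let $h$ and $\hat h$ be solutions on $[t_0,t_1]$, neither extinct at $t_1$. Every component of $\{\hat h>h\}\subset S^n\times[t_0,t_1]$ meets $\{t=t_0\}$.*

*Proof.* For smooth strictly convex solutions, $\hat h-h$ solves a linear parabolic equation, and the claim is the maximum principle. In general, approximate $\hat h$ from below and $h$ from above. The corresponding sets lie in $\{\hat h>h\}$ and eventually contain any given point of it. ∎

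The next statement is an instance of the reflection principle of Chow–Gulliver [CG].

**Corollary 2.3** (ordering of axes). *Suppose that the initial body is a centred coordinate ellipsoid, or the product of one with a convex body. If the semi-axes of the ellipsoid satisfy $a_i\le a_j$, then $h(e_i,t)\le h(e_j,t)$ for all $t$.*

*Proof.* Obtain $\hat h$ from $h$ by exchanging $x_i$ and $x_j$. By symmetry, $\hat h=h$ on $\{|x_i|=|x_j|\}$. Initially $\hat h\le h$ on $\{|x_i|<|x_j|\}$, and by Lemma 2.2 this persists. ∎

## 3. Lifetime and displacement estimates

In this section the constants depend only on $n$ and $\alpha$. For a centred ellipsoid $E$ with semi-axes $a_1,\dots,a_{n+1}$ we define
$$J(E)=|E|\int_{S^n}h_E^{1-\frac1\alpha}\,dx=c_n\int_{S^n}\Big(\sum_i\frac{u_i^2}{a_i^2}\Big)^{-\gamma/2}du .\tag{3.1}$$
The second expression comes from the substitution $x=A^{-1}u/|A^{-1}u|$, where $E=AB^{n+1}_1$.

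**Lemma 3.1** (lifetime). *If a translate of $\mathcal K$ lies in $E$, then $T(\mathcal K)\le C|E|^{2\alpha}J(E)^{-\alpha}$. If moreover $\alpha<1$, then*
$$T(\mathcal K)\ge c\,\frac{|\mathcal K|}{|E|}\,|E|^{2\alpha}J(E)^{-\alpha}.$$

*Proof.* Assume $\mathcal K\subset E$. Monotonicity of mixed volumes gives $\int h_Ef\le(n+1)|E|$ along the flow. Let $\omega$ be the probability measure proportional to $h_E^{1-1/\alpha}dx$. By Jensen's inequality,
$$-\frac d{dt}\int\frac h{h_E}\,d\omega=\int\big(h_E^{1/\alpha}f\big)^{-\alpha}d\omega\ge\Big(\frac{(n+1)|E|^2}{J(E)}\Big)^{-\alpha}.$$
Since $|h|\le h_E$, the upper bound follows. For $\alpha<1$, Hölder's inequality gives
$$-\frac d{dt}|\mathcal K_t|=\int f^{1-\alpha}\le\Big(\int h_Ef\Big)^{1-\alpha}\Big(\int h_E^{1-\frac1\alpha}\Big)^{\alpha}\le C|E|^{1-2\alpha}J(E)^\alpha,$$
and this yields the lower bound. ∎

**Lemma 3.2** (inner barrier). *Let $t_0<t_1$, let $X\in\mathcal K_{t_0}$, and let $E\subset\mathcal K_{t_1}$ be a centred ellipsoid. Then*
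$$(1-C\eta)_+X\in\mathcal K_{t_1},\qquad\text{where }\ \eta=\big((t_1-t_0)\,|E|^{-2\alpha}|X|^\sigma\big)^\kappa .$$

*Proof.* Let $\delta(t)=2\eta+C_1\eta\frac{t-t_0}{t_1-t_0}$. We may assume $0<(2+C_1)\eta<1$. By convexity, the ellipsoid $(1-\delta(t))X+\eta E$ lies in the interior of $\mathcal K_t$ at $t=t_0$. Suppose that it first touches $\Sigma_t$ at some $t\le t_1$, with normal $\nu$. Then
$$h_E(\nu)\le h(\nu,t)=(1-\delta)X\cdot\nu+\eta h_E(\nu),$$
so $0<h_E(\nu)\le2X\cdot\nu\le2|X|$. The Gauss curvature of $\eta E$ at $\nu$ is $c_n\eta^{-n}|E|^{-2}h_E(\nu)^{n+2}$. Hence the speed of $\Sigma_t$ at the contact point is at most
$$C\eta^{-n\alpha}|E|^{-2\alpha}|X|^\sigma\,X\cdot\nu=\frac{C\eta}{t_1-t_0}\,X\cdot\nu .$$
At a first contact this speed is at least $\delta'X\cdot\nu$. This is impossible if $C_1>C$. ∎

The next lemma is an affine version of the fact that cylindrical pieces move at once when the power is small; compare [A3, AMZ].

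**Lemma 3.3** (outer barrier). *Suppose that $k\alpha<1$ and $\mathcal K_{t_0}\subset A(B_1^m\times B_1^k)$. Let $N$ be an upper bound for $|A^{-T}(y,0)|+|A^{-T}(0,z)|$ on $A^{-1}\mathcal K_{t_0}$, for example $N=2\|A^{-1}\|$. Then $\mathcal K_t\subset A(B^m_{1-\delta}\times B^k_1)$ for $t>t_0$, where*
$$\delta=c\,\min\big\{1,\ (t-t_0)|\det A|^{-2\alpha}N^{-\sigma}\big\}^{\frac1{1-k\alpha}} .$$

*Proof.* We compare $A^{-1}\mathcal K_t$ with the region $\{|y|\le1-\delta(t)(1+|z|^2)\}$, where $0\le\delta\le\frac14$. At a contact point we have $|z|\le1$ and $|y|\ge\frac12$. The normal there is proportional to $(y/|y|,2\delta z)$, so $|A^{-T}\nu|\le2N$. The barrier has Gauss curvature at least $c\delta^k$ and normal speed at most $2\delta'$. By (2.2), no first contact occurs if
$$\delta'=c'|\det A|^{-2\alpha}N^{-\sigma}\delta^{k\alpha}$$
with $c'$ small. Since $k\alpha<1$, this equation has a solution with $\delta(t_0)=0$ that is positive afterwards. We follow it until $\delta=\frac14$. ∎

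## 4. Ancient flows in cylinders

### 4.1. Non-existence for small power

*Proof of Theorem 1.1(a).* Let $t\le-2$. The body $\mathcal K_t$ contains a fixed ball, and by (2.1) its diameter is at most $C|t|$. Here the constants may depend on the solution.

Suppose that $\alpha\le\frac1{k+1}$ and that the circumradius $a(t)$ of the projection of $\mathcal K_t$ to $\mathbb R^m$ is bounded. Let $F$ be the Löwner ellipsoid of the projection to $\mathbb R^k$. After a translation depending on $t$,
$$\mathcal K_t\subset B^m_{a(t)}\times F=A(B_1^m\times B_1^k),\qquad\|A^{-1}\|\le C .$$
The volume of a convex body is at least $c$ times the volume of a projection times the volume of any orthogonal section (Rogers–Shephard; see [S]). Hence $|\mathcal K_t|\ge c|\det A|$.

The ellipsoid $E=\sqrt2AB_1^{n+1}$ has $m$ semi-axes bounded by $C$, and all its semi-axes are at most $C|t|$. Write $u'$ for the $\mathbb R^m$ component of $u$. Since $\gamma\le m$,
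$$J(E)\le C\int_{S^n}\min\{|u'|^{-\gamma},|t|^\gamma\}\,du\le C\log|t| .$$
Lemma 3.1 gives $|t|\,|\det A|^{-2\alpha}\ge c(\log|t|)^{-\alpha}$. We apply Lemma 3.3 on $[t,t/2]$. Because $\frac\alpha{1-k\alpha}\le1$, we obtain
$$a(t/2)\le\Big(1-\frac c{\log|t|}\Big)a(t).$$
The harmonic series diverges, so $a(-2^j)\to\infty$. This is a contradiction.

Now let $\alpha\le\frac1{n+1}$ and $e\in S^n$. By John's theorem, after a translation we can choose $A$ such that $\mathcal K_t\subset A([-1,1]\times B_1^n)$ and $|\mathcal K_t|\ge c|\det A|$, with the face $A(\{1\}\times B^n_1)$ in the supporting hyperplane of normal $e$. Put $a_1=\|A^{-1}\|^{-1}\ge c$. Since $\gamma\le1$, the same computation gives $J(E)\le Ca_1^\gamma\log|t|$, and therefore
$$|t|\,|\det A|^{-2\alpha}a_1^\sigma\ge c(\log|t|)^{-\alpha}.$$
Lemma 3.3 with $k=n$ yields $h(e,t)-h(e,t/2)\ge c/\log|t|$. Hence $h(e,t)\to\infty$ for every $e$, and the solution is entire. ∎

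### 4.2. Construction for large power

Let $\alpha>\frac1{k+1}$ and assume $0\in\Omega$. Consider the solution $\mathcal K_t$, $-T\le t<0$, starting from $\overline\Omega\times F$. Here $F\subset\mathbb R^k$ is the centred coordinate ellipsoid with semi-axes $j,\dots,j,\ell$, and we assume that
$$\ell=j,\qquad\text{or}\qquad \ell>j\ \text{ and }\ \alpha<\tfrac12 .$$
In the second case $k\ge2$ and $m<\gamma<n$.

Write $z=(z',z_k)$. Let $r(t)$ and $l(t)$ be the maxima of $|z'|$ and $|z_k|$ on $\mathcal K_t$, with $r=l$ if $k=1$. By Corollary 2.3, $r\le l$. Let $\Omega_t$ be the section of $\mathcal K_t$ by $\{z=0\}$. By symmetry it is also the projection to $\mathbb R^m$.

**Proposition 4.1** (the cross-section persists). *There are $r_0,\Lambda,C>1$ and $\epsilon>0$, depending only on $n,\alpha,\Omega$, with the following property. Let $j>r_0$, and let $t_*$ be the time at which $r=r_0$. Then for $-T\le t\le t_*$,*
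$$\Omega_t\supset(1-Cr(t)^{-\epsilon})\overline\Omega\supset\tfrac34\overline\Omega,\tag{4.1}$$
$$r(\Lambda t)\ge2r(t)\quad\text{if }\Lambda t\ge-T.\tag{4.2}$$

By the Harnack inequality, $r$ is strictly decreasing once it is below $j$. So $t_*$ is well defined and depends continuously on $\ell$.

*Proof.* We work on the maximal initial interval on which $r\ge r_0$ and $\Omega_t\supset\frac12\overline\Omega$. Let $E_t$ be the ellipsoid with $m$ semi-axes $1$, with $k-1$ semi-axes $r(t)$, and with last semi-axis $l(t)$. Convexity and symmetry give
$$cE_t\subset\mathcal K_t\subset CE_t .\tag{4.3}$$

We first prove (4.2). Suppose $\ell=j$, so that $r=l$. If $r(\Lambda t)<2r(t)$, then $\mathcal K_{\Lambda t}\subset C\mathcal K_t$ by (4.3). Comparing lifetimes gives $\Lambda\le C$. So (4.2) holds for large $\Lambda$.

Suppose $\alpha<\frac12$. Since $m<\gamma<m+k-1$, we can integrate (3.1) first over $\mathbb R^m$ to get
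$$J(E_t)\le C\int_{B_1^{k-1}}\Big(\frac{|u''|}r\Big)^{m-\gamma}du''\le Cr^{\gamma-m}.$$
Thus $|t|\ge c|E_t|^{2\alpha}r^{m\alpha-\sigma}$ by Lemma 3.1. Let $\Omega\subset B^m_{C_0}$ and $\tilde r=r(1-C_0^2/r)^{-1/2}$, and put
$$A=\operatorname{diag}(\sqrt r\,I_m,\ \tilde r\,I_{k-1},\ l).$$
Then $\mathcal K_t\subset A(B^n_1\times[-1,1])$. We apply Lemma 3.3 to the splitting $\mathbb R^n\times\mathbb R$. Since $A^{-T}A^{-1}(y,z',z_k)=(y/r,\ z'/\tilde r^2,\ z_k/l^2)$, we may take $N=C/r$. Also $\det A\asymp r^{m/2}|E_t|$, so
$$|t|\,(\det A)^{-2\alpha}N^{-\sigma}\ge c .$$
It follows that $r(t/2)\le(1-c)\tilde r\le(1-\frac c2)r(t)$ when $r_0$ is large. Iteration gives (4.2).

In both cases, restricting (3.1) to $\{|u'|\le1/r\}$ gives $J(E_t)\ge cr^{\gamma-m}$. By Lemma 3.1,
$$|t|\,|E_t|^{-2\alpha}\le Cr(t)^{-\alpha(\gamma-m)} .$$
Put $t'=\max\{\Lambda t,-T\}$ and $\epsilon=\alpha\kappa(\gamma-m)>0$. Lemma 3.2 with $E=cE_t$ shows that
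$$\Omega_t\supset(1-Cr(t)^{-\epsilon})\,\Omega_{t'} .$$
We iterate back to the initial time. By (4.2) the losses are dominated by a geometric series, and we obtain (4.1) for large $r_0$. In particular, the interval can only end when $r=r_0$. ∎

*Proof of Theorem 1.1(b) and (c).* Let $q=1$, or let $q>1$ and $\alpha<\frac12$. We claim that for each $j>r_0$ there is $\ell\ge j$ with $l(t_*)=qr_0$. For $q=1$ we take $\ell=j$. For $q>1$, note that (4.2) bounds $T/|t_*|$ independently of $\ell$. By (2.1), $l(t_*)\to\infty$ as $\ell\to\infty$, and the claim follows by continuity.

Now let $j\to\infty$. By (4.3), the bodies $\mathcal K_{t_*}$ lie between two fixed balls, so $|t_*|\asymp1$. By (2.1), $T\to\infty$ and the solutions are uniformly bounded on compact time intervals. A subsequence therefore converges to an ancient solution in $\overline\Omega\times\mathbb R^k$ satisfying (4.1)–(4.3). Its swept region is convex and contains $\Omega\times\{0\}$ and $\{0\}\times\mathbb R^k$, so it equals $\Omega\times\mathbb R^k$. For $q=1$ the solution is $O(k)$-invariant, which proves (b).

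A congruence between two of these solutions preserves the direction $\mathbb R^k$. In any one solution, the projections of the slices to $\mathbb R^k$ that have inradius at most $r_0$ have bounded diameter. In the solution with parameter $q$, one such projection has diameter at least $2qr_0$. Hence there are infinitely many congruence classes. ∎

## 5. Blow-down of symmetric flows

From now on all solutions are invariant. Fix unit vectors $e'\in\mathbb R^m$ and $e''\in\mathbb R^k$, extend $h$ with degree one, and set
$$H(p,t)=h(pe'+e'',t),\qquad y=H_p,\qquad z=H-pH_p,\qquad w=-H_t\qquad(p>0).$$
So $y$ and $z$ now denote the radial coordinates of the point with normal direction $pe'+e''$. As $p$ increases, $y$ increases and $z$ decreases. Also
$$\max\{pa,l\}\le H\le pa+l,\qquad z\ge l-pa,\qquad y\ge a-l/p.\tag{5.1}$$
The principal radii are $(1+p^2)^{3/2}H_{pp}$, $\ y\sqrt{1+p^2}/p$ and $z\sqrt{1+p^2}$, with multiplicities $1$, $m-1$ and $k-1$. Hence the flow is the case $b=\varepsilon=1$ of
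$$w^{1/\alpha}H_{pp}\,y^{m-1}z^{k-1}=\psi(p):=b\,p^{m-1}(\varepsilon^2+p^2)^{-\gamma/2}.\tag{5.2}$$
Since $z_p=-pH_{pp}$, we can also write this as
$$(y^m)_p=m\,\psi\,w^{-1/\alpha}z^{1-k},\qquad -(z^k)_p=k\,p\,\psi\,w^{-1/\alpha}y^{1-m}.\tag{5.3}$$

**Lemma 5.1** (regularity). *Let $t_0<t_1<0$.*

*(i) If $H(\cdot,t_1)<H(\cdot,t_0)$ on $[0,p_0]$, then $H$ is a smooth solution of (5.2) on $(0,p_0)\times(t_1,0)$, and $y(0+,t)=0$.*

*(ii) If $\mathcal K_{t_1}\subset\operatorname{int}\mathcal K_{t_0}$, the solution is smooth and strictly convex for $t>t_1$.*

*In particular, every invariant solution shrinks to a round point.*

*Proof.* Consider smooth invariant approximations on $[t_1,t_2]$, with $t_2<0$. By the Harnack inequality their speeds are uniformly bounded above. They are also bounded below for $p\le p_0$ in case (i), and everywhere in case (ii).

We integrate (5.3) from $y(0)=0$ and from $z(\infty)=0$. The upper speed bound gives $y\ge c\min\{p,1\}$ and $z\ge c\min\{1,1/p\}$. The lower speed bound then gives the reverse inequalities in the relevant range. So all principal radii are $\asymp1$ there. The equation is then uniformly parabolic and concave, and the estimates of Krylov and Schauder [L] apply. The last assertion follows from (ii) and [BCD]. ∎

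We call an invariant ancient solution *elongated* if $l/a\to\infty$ as $t\to-\infty$.

**Lemma 5.2** (alternatives). *An invariant ancient solution is a shrinking ball, or is elongated, or has $l/a\to0$. An elongated solution satisfies*
$$l(t')\ge c\,(t'/t)^\kappa\,l(t)\qquad\text{for }t'\le t\ll0 .\tag{5.4}$$

*Proof.* Let $q=1-\frac1\alpha>-(n+1)$. Let $M_q(h)$ be the $q$-th power mean of $h$ on $S^n$, which is the geometric mean if $q=0$. The entropy $\mathcal E=|\mathcal K_t|^{-\frac1{n+1}}M_q(h)$ is nonincreasing [A1, AGN]. Indeed, with $v=-h_t/h$ we have $h^q=v^{1/\alpha}hf$, and
$$\frac d{dt}\log\mathcal E=\frac{\int v\,hf}{\int hf}-\frac{\int v^{1+1/\alpha}hf}{\int v^{1/\alpha}hf}\le0 .$$
We have $M_q(h)\ge M_{-(n+1)}(h)$, with equality only for constant $h$. So by the Blaschke–Santaló inequality, balls are the only minimizers of $\mathcal E$ among origin-symmetric bodies.

If $e=l/a\ge1$, then $h(x)\asymp l\,(|x'|/e+|x''|)$. According as $q>-k$, $q=-k$ or $q<-k$, this gives
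$$\mathcal E\asymp e^{\frac m{n+1}},\qquad e^{\frac m{n+1}}(\log2e)^{-\frac1k},\qquad e^{\frac k{|q|}-\frac k{n+1}} .\tag{5.5}$$
Each of these is a positive power of $e$, up to a logarithm.

Suppose that $l/a\asymp1$ along a sequence $t_i\to-\infty$. Then $\mathcal E$ has a finite limit at $t=-\infty$. A subsequence of $|t_i|^{-\kappa}\mathcal K_{|t_i|t}$ converges on $[-1,0)$ to a solution whose entropy is constantly equal to this limit. That solution becomes round, so the limit is the minimal value. Hence every $\mathcal K_t$ is a ball. If there is no such sequence, then $l/a$ tends to $0$ or to $\infty$.

For an elongated solution, (5.5) and monotonicity give $e(t')\ge c\,e(t)$ for $t'\le t\ll0$. Thus $\mathcal K_{t'}\subset C\frac{l(t')}{l(t)}\mathcal K_t$. Comparing lifetimes gives (5.4). ∎

**Lemma 5.3** (existence). *An elongated solution exists.*

*Proof.* We prescribe the shape at a fixed time, as in [W]. Start at time $-j$ from the invariant ellipsoid with lifetime $j$ and ratio $l/a=e_0\ge1$. The ratio at $t=-1$ equals $1$ if $e_0=1$, and by (2.1) it is at least $\kappa e_0/j$. So it equals $2$ for some $e_0$. By (2.1), a subsequence of these solutions converges as $j\to\infty$ to an ancient solution. The limit is not round, and $l\ge a$ by Corollary 2.3. By Lemma 5.2 it is elongated. ∎

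The rest of this section proves the following result.

**Theorem 5.4** (unique blow-down). *There are exponents $0\le\beta_1<\beta_2$ and an invariant body $S$, depending only on $m,k,\alpha$, with the following property. For every elongated solution and all $t_i\to-\infty$,*
$$\mathcal K^i_t:=\operatorname{diag}(a(t_i),l(t_i))^{-1}\mathcal K_{|t_i|t}\ \longrightarrow\ \operatorname{diag}(|t|^{\beta_1},|t|^{\beta_2})\,S$$
*locally uniformly in $t<0$. The quotients $w^i/H^i$ converge uniformly in $p$ and locally uniformly in $t$, and the limit is positive and continuous for $0\le p<\infty$. If $\beta_1>0$, this also holds at $p=\infty$, and the solution is smooth and strictly convex. Finally, $H_S$ is $C^1$ on $(0,\infty)$, and $pH_S'/H_S$ is strictly increasing.*

By Lemma 5.1(i) and (2.2), $\mathcal K^i_t$ solves (5.2) for all $p>0$, with $y(0+)=0$ and
$$\varepsilon_i=\frac al\to0,\qquad b_i^\alpha=|t_i|\,a^\sigma(a^ml^k)^{-2\alpha}\qquad(a=a(t_i),\ l=l(t_i)).$$
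By (2.1) and concavity in $t$, a subsequence converges locally uniformly to a family of convex bodies. Denote their displacements by $\bar a(t)$ and $\bar l(t)$. We have $\bar a(-1)=\bar l(-1)=1$, and $\bar l(0-)=0$ by (5.4).

Concavity gives $w^i\le H^i/|t|$. It also gives $w^i(p,t)\ge\frac{H^i(p,t')-H^i(p,t)}{t-t'}$ for $t'<t$. Together with (5.4), this shows that $w^i\asymp1$ for bounded $p$ and for $t$ in compact sets.

At $t=-1$ we have $y(2)\ge\frac12$ and $y+z\ge1$. So integrating (5.2) over $0<p<2$ yields
$$\int_0^2\psi_i\,dp\asymp1 .\tag{5.6}$$

The derivatives of concave functions converge wherever the limit is differentiable. Hence the assertion on $w^i/H^i$ will follow once the limit is identified and its time derivative is seen to be continuous on $S^n\times(-\infty,0)$.

### 5.1. Blow-down for large power

*Proof of Theorem 5.4 for $\alpha\ge\frac1{k+1}$.* Here $\gamma\ge m$, so $p^{m-1-\gamma}$ is not integrable at $0$. By (5.6), $b_i\to0$. Along a subsequence, $\psi_i\,dp$ converges on bounded sets to a point mass $c_0>0$ at $p=0$.

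By (5.2) and weak continuity of surface area measures, the limit bodies have no area with normals in $\{0<p<\infty\}$. They are therefore the products $B^m_{\bar a(t)}\times B^k_{\bar l(t)}$.

Apply Lemma 3.2 to the original solution between two times comparable to $t_i$, with $X\in\mathbb R^m\times\{0\}$. Then $\eta\le Cb_i^{\alpha\kappa}\to0$. Hence $\bar a\equiv1$, and the limit of $H^i$ is $p+\bar l(t)$.

Let $t$ be a point of differentiability of the concave function $\bar l$. Then $w^i\to-\bar l'(t)$ and $z^i\to\bar l(t)$ uniformly on $(0,2]$, while $y^i(2)\to1$. Integrating (5.3) gives
$$(-\bar l')^{1/\alpha}\,\bar l^{\,k-1}=mc_0 .$$
So $\bar l^{\,1+(k-1)\alpha}$ is affine in $t$, and it must equal $|t|$. The theorem holds with $\beta_1=0$, $\beta_2=\frac1{1+(k-1)\alpha}$ and $H_S=1+p$. ∎

### 5.2. Blow-down for small power

Now let $\alpha<\frac1{k+1}$, that is, $\gamma<m$. By (5.6), $b_i\asymp1$ along every sequence. Lemma 3.3 with $A=\operatorname{diag}(a,l)$ then gives $a(t/2)\le(1-c)a(t)$ for $t\ll0$. Together with (5.4), this shows $\mathcal K_{\Lambda t}\supset2\mathcal K_t$ for a fixed $\Lambda$. So the solution is smooth and strictly convex, and
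$$v:=w/H\asymp1/|t|\qquad\text{for all }p,\text{ when }t\ll0 .$$

We argue as in Lemma 5.1, using (5.1) and (5.3). The convergence is smooth on compact subsets of $\{0<p<\infty\}$. The limit, which we again call $H$, solves (5.2) with $\varepsilon=0$. It has $v\asymp1/|t|$, $\ y(0+)=0$ and $z(\infty)=0$. Integrating (5.3) from both ends gives, for $-4\le t\le-1$,
$$y\asymp p^{1-\gamma/m},\ \ z\asymp1\quad(p\le1),\qquad\qquad y\asymp1,\ \ z\asymp p^{-1}\quad(p\ge1).\tag{5.7}$$
The constants do not depend on the sequence $t_i$. So the same bounds hold after renormalizing the limit at any other time.

We introduce
$$s=\log p,\qquad\xi=\frac{py}H\in(0,1),\qquad R=\frac{pHH_{pp}}{yz},\qquad\chi=(\log v)_s .$$
A diagonal map shifts $s$ and leaves $\xi$, $R$ and $\chi$ unchanged. Directly from the definitions,
$$(\log H)_s=\xi,\quad(\log y)_s=(1-\xi)R,\quad(\log z)_s=-\xi R,\quad\xi_s=\xi(1-\xi)(1+R).$$
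Equation (5.2) reads $v^{1/\alpha}R\,y^mz^kH^{n+1-\gamma}=b\,p^{m-\gamma}$. Thus $R\asymp1$ by (5.7), and logarithmic differentiation gives
$$\frac\chi\alpha=-\frac{R_s}R+(1-\xi)(m-\gamma-mR)+k\xi(R-1).\tag{5.8}$$

A solution of the form $\operatorname{diag}(|t|^{\beta_1},|t|^{\beta_2})S$ with $\beta_1=(1-\mu)\beta_2$ has $v=\beta_2(1-\mu\xi)/|t|$. For such a solution, (5.8) becomes an equation for $R=\bar R(\xi)$:
$$\frac{1+\bar R}{\bar R}\,\bar R'=\frac{m-\gamma-m\bar R}\xi+\frac{k(\bar R-1)}{1-\xi}+\frac{\mu(1+\bar R)}{\alpha(1-\mu\xi)},\qquad\bar R(0)=1-\frac\gamma m,\quad\bar R(1)=1.\tag{5.9}$$
The scaling of (5.2) requires
$$\beta_1=(1-\mu)\beta_2,\qquad(2m\alpha-\sigma)\beta_1+2k\alpha\beta_2=1 .\tag{5.10}$$
Scaling alone does not determine $\mu$. This is self-similarity of the second kind, as in King's work on fast diffusion [Ki].

**Lemma 5.5** (the profile). *There is $\mu\in(0,1)$ for which (5.9) has a positive solution analytic on $[0,1]$.*

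*Proof.* Let $\zeta=\xi$ or $\zeta=1-\xi$. At each endpoint the equation has the Briot–Bouquet form $\zeta\,dR/d\zeta=G(\zeta,R,\mu)$. Here $G$ is analytic, with $G=0$ and $G_R<0$ at the prescribed boundary value. Hence there are unique solutions $R^0_\mu$ and $R^1_\mu$ with these boundary values, analytic at $\xi=0$ and $\xi=1$ respectively, and they depend continuously on $\mu\in[0,1)$. Since $|R'|\le CR$ on compact subsets of $(0,1)$, both extend to positive solutions on $(0,1)$.

For $\mu=0$, the right side of (5.9) equals $-\gamma/\xi<0$ where $R=1$. Moreover $(R^1_0)'(1)=-\frac\gamma{k+2}$. It follows that $R^0_0<1<R^1_0$ on $(0,1)$.

On $[0,\frac12]$ the equation stays regular at $\mu=1$. So $R^0_\mu(\frac12)$ has a positive limit as $\mu\to1$.

For $R=R^1_\mu$ and $\zeta=1-\xi\le\frac12$, the equation gives
$$\zeta\frac d{d\zeta}\log R\le-k\,\frac{R-1}{R+1}-\frac{\mu\zeta}{\alpha(1-\mu+\mu\zeta)}+2m\zeta .$$
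Let $\zeta_0=\frac1{8m}$. For $\zeta\le\zeta_0$ the right side is negative where $R=2$, so $R\le2$ on $[0,\zeta_0]$. Let $\zeta_1=(2k+1)(1-\mu)/\mu$. Since $\frac1\alpha>k+1$, the right side is at most $-\frac14$ on $[\zeta_1,\zeta_0]$. Hence
$$R^1_\mu(\tfrac12)\le C\zeta_1^{1/4}\to0\qquad\text{as }\mu\to1.$$
So $R^0_\mu(\frac12)=R^1_\mu(\frac12)$ for some $\mu\in(0,1)$. ∎

Fix such $\mu$ and $\bar R$. Put $g(\xi)=\frac{1+\bar R}{1-\mu\xi}$, and let $\Xi$ be a primitive of $\frac1{\xi(1-\xi)g}$. On the limit solution we define
$$\Phi=\Xi(\xi)-s+\mu\log H .$$
Geometrically, $\Phi$ records which diagonal image of the self-similar solution is tangent to the given solution at a given point. A diagonal map changes $\Phi$ by an additive constant.

**Lemma 5.6** (evolution of $\Phi$). *We have $g\,\Phi_s=R-\bar R(\xi)$ and $\Phi_t=P\,(\Phi_{ss}+Q\,\Phi_s)$, where*
$$P=\frac{\alpha v}{\xi(1-\xi)R},\qquad Q=R\big(m(1-\xi)-k\xi\big)+\xi(1-\xi)\Big((1+R)\frac{g'}g-\frac{\bar R'}{\bar R}\Big).$$

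*Proof.* First, $\Phi_s=\frac{1+R}g-(1-\mu\xi)=\frac{R-\bar R}g$. Next, $(\log H)_t=-v$, and so $\xi_t=-v\chi$. With $\bar\chi=-\mu\,\xi(1-\xi)g$ this gives
$$\Phi_t=\frac{v\,(\bar\chi-\chi)}{\xi(1-\xi)g}.$$
Equation (5.9) says that
$$\frac{\bar\chi}\alpha=-\xi(1-\xi)\frac{(1+\bar R)\bar R'}{\bar R}+(1-\xi)(m-\gamma-m\bar R)+k\xi(\bar R-1).$$
Put $D=R-\bar R$, so that $R_s=D_s+\xi(1-\xi)(1+R)\bar R'$. Subtracting (5.8), we get
$$\frac{\bar\chi-\chi}\alpha=\frac{D_s}R+\Big(m(1-\xi)-k\xi-\frac{\xi(1-\xi)\bar R'}{R\bar R}\Big)D .$$
Substituting $D=g\Phi_s$ finishes the proof. ∎

**Proposition 5.7** (Liouville theorem). *The function $\Phi$ is constant.*

*Proof.* We work on $\mathbb R\times[-4,-1]$. By (5.7), $\xi\asymp p^{2-\gamma/m}$ for $p\le1$, and $1-\xi\asymp p^{-2}$ for $p\ge1$. The boundary values of $\bar R$ give
$$\Xi=\frac{\log\xi}{2-\gamma/m}-\frac{1-\mu}2\log(1-\xi)+O(1).$$
Since $H\asymp1+p$, we conclude that $|\Phi|\le C$.

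Furthermore, $Q$ is bounded and $P$ is locally bounded. There are uniform constants $c_0$ and $L$, with $e^{-L}\le c_0/2$, such that
$$P\ge c_0e^{|s|},\qquad sQ\le0\ \text{ for }|s|\ge L .$$
Let $\varphi$ be smooth, with $\varphi=|s|$ for $|s|\ge L$. Then $\varphi+Ct$ is a supersolution that tends to infinity with $|s|$. So the maximum principle holds for bounded solutions, with no condition at $s=\pm\infty$.

Suppose that $\Phi(\cdot,-4)$ is not constant. Apply an affine function to $\Phi$ so that its infimum and supremum at $t=-4$ are $0$ and $1$, and so that $\Phi(0,-3)\ge\frac12$. The Krylov–Safonov Harnack inequality [L] gives a uniform $\delta>0$ with $\Phi\ge\delta$ on $[-L,L]\times[-2,-1]$. For every $\eta>0$, the function
$$\delta\Big(t+2-\frac{e^{-L}-e^{-|s|}}{c_0}\Big)-\eta|s|$$
is a subsolution on $\{|s|\ge L\}\times[-2,-1]$. It lies below $\Phi$ on the parabolic boundary and for large $|s|$. Letting $\eta\to0$, we get $\Phi(\cdot,-1)\ge\delta/2$.

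We may renormalize at any time. So the original $\Phi$ satisfies, for all $t<0$,
$$\operatorname{osc}\Phi(\cdot,t)\le(1-\tfrac\delta2)\operatorname{osc}\Phi(\cdot,4t),\qquad\operatorname{osc}\Phi(\cdot,t)\le C.$$
Hence $\Phi_s\equiv0$, and then $\Phi_t\equiv0$. ∎

*Proof of Theorem 5.4 for $\alpha<\frac1{k+1}$.* We now know that $R=\bar R(\xi)$ and $\chi=\bar\chi$. The equations
$$\xi_s=\xi(1-\xi)(1+\bar R(\xi)),\qquad(\log H)_s=\xi$$
determine a body up to diagonal maps. Let $S$ be the one whose displacements are both $1$. Its function $\xi$ is strictly increasing, and the slices of the limit are $\operatorname{diag}(\bar a,\bar l)S$.

Since $\chi=\bar\chi=(\log(1-\mu\xi))_s$, we have $v=v_0(t)(1-\mu\xi)$. Letting $p\to0$ and $p\to\infty$ gives $\bar l'=-v_0\bar l$ and $\bar a=\bar l^{\,1-\mu}$. Define $\beta_1,\beta_2$ by (5.10). By (5.2), $v_0$ is a constant multiple of $\bar a^\sigma(\bar a^m\bar l^k)^{-2\alpha}=\bar l^{-1/\beta_2}$. Hence $\bar l^{\,1/\beta_2}$ is affine in $t$, and it equals $|t|$. The limit is therefore independent of the subsequence and of the solution. ∎

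Elongated solutions exist, and their blow-down determines $\mu$. So the number $\mu$ in Lemma 5.5 is unique.

## 6. Uniqueness of pancakes and sausages

### 6.1. Comparison by intersections

For invariant bodies we write $\mathcal K\preceq\hat{\mathcal K}$ if there are no $p_1<p_2$ with
$$\hat H(p_1)>H(p_1)\qquad\text{and}\qquad\hat H(p_2)<H(p_2).$$
This relation is preserved by diagonal maps and by Hausdorff limits. If it holds in both directions, then one body contains the other. We use the following weak form of the Sturm principle; compare [An].

**Lemma 6.1** (preservation). *The relation $\preceq$ is preserved by the flow.*

*Proof.* The quotient of $S^n\times[t_0,t_1]$ by $O(m)\times O(k)$ is a rectangle. Suppose that $p_1<p_2$ violate the relation at time $t_1$. By Lemma 2.2, these points are joined to $\{t=t_0\}$ by paths in $\{\hat h>h\}$ and $\{\hat h<h\}$ respectively. The paths are disjoint, so their endpoints come in the same order. Thus the relation also fails at $t_0$. ∎

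**Lemma 6.2** (comparison in the distant past). *Let $\mathcal K$ and $\hat{\mathcal K}$ be elongated solutions. Let $t_i,\hat t_i\to-\infty$ and $\lambda_i>0$ be such that $\mathcal K_{t_i}$ and $\lambda_i\hat{\mathcal K}_{\hat t_i}$ have the same displacements. Fix $\theta>1$ and $\tau\in\mathbb R$. Then for large $i$,*
$$\hat{\mathcal K}^{\lambda_i/\theta}_{t_i+\tau}\ \preceq\ \mathcal K_{t_i}\ \preceq\ \hat{\mathcal K}^{\theta\lambda_i}_{t_i+\tau}.$$

*Proof.* We prove the second relation. The first follows in the same way with the inequalities reversed.

If two invariant bodies have the same displacements, each lies in twice the other. Comparing lifetimes gives $|t_i|\asymp\lambda_i^{1/\kappa}|\hat t_i|$. Hence
$$\hat{\mathcal K}^{\theta\lambda_i}_{t_i+\tau}=\theta\lambda_i\hat{\mathcal K}_{\rho_i\hat t_i}\qquad\text{with }\rho_i\asymp1 .$$
Suppose that the relation fails along a subsequence, on which $\rho_i\to\rho$. Apply $\operatorname{diag}(a(t_i),l(t_i))^{-1}$ to both bodies, and call the resulting functions $H_i$ and $\hat H_i$. By Theorem 5.4, the bodies converge to
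$$S\qquad\text{and}\qquad\hat S=\operatorname{diag}(A_1,A_2)S,\qquad A_j=\theta\rho^{\beta_j}.$$

Since the relation fails, there are $p_i\in(0,\infty)$ at which
$$\hat H_i=H_i,\qquad\hat y_i\le y_i,\qquad\hat z_i\ge z_i .\tag{6.1}$$
We may assume $p_i\to p_*\in[0,\infty]$. The support functions of $S$ and $\hat S$ agree in the limiting direction, so $A_1$ and $A_2$ cannot both exceed $1$. This forces $\rho<1$, and hence $A_1>A_2$.

*Case 1: $0<p_*<\infty$.* The functions $\xi=py/H$ of the two limits satisfy
$$\xi_{\hat S}(p_*)=\xi_S(A_1p_*/A_2)>\xi_S(p_*).$$
The derivatives of the convex functions $H_i$ and $\hat H_i$ converge near $p_*$. This contradicts (6.1).

*Case 2: $p_*=0$.* Then $A_2=1<A_1$. Both bodies are slices of solutions of (5.2) with the same $\varepsilon_i$. The singular factor therefore cancels in (5.3):
$$\frac{(\hat y_i^{\,m})_p}{(y_i^m)_p}=\text{const}\cdot\Big(\frac{w_i}{\hat w_i}\Big)^{1/\alpha}\Big(\frac{z_i}{\hat z_i}\Big)^{k-1}.$$
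Fix $0<\eta<m\log A_1$. By Theorem 5.4 and (5.1), there is $p_0>0$ such that, for large $i$, the logarithm of the right side oscillates by at most $\eta$ on $(0,p_0]$. Since $y_i(0+)=\hat y_i(0+)=0$, the same is true of $\log(\hat y_i/y_i)^m$. At $p_0$ the quotient $\hat y_i/y_i$ tends to
$$A_1\,y_S(A_1p_0)/y_S(p_0)\ge A_1 .$$
So $\hat y_i>y_i$ on $(0,p_0]$ for large $i$, contradicting (6.1).

*Case 3: $p_*=\infty$.* Then $A_1=1>A_2$. Since $\theta>1$, this is possible only if $\beta_1>0$. In that case the solutions are smooth and strictly convex, so $z_i(\infty)=\hat z_i(\infty)=0$. The limits of $w/H$ are positive and continuous at $p=\infty$.

We repeat the argument of Case 2 with the second equation in (5.3). It shows that $\log(\hat z_i/z_i)$ has arbitrarily small oscillation on $[p_0,\infty)$ when $p_0$, and then $i$, is large. At $p_0$ the quotient tends to $A_2\,z_S(p_0/A_2)/z_S(p_0)\le A_2<1$. This contradicts (6.1) again. ∎

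*Proof of Theorem 1.2.* By Lemmas 5.2 and 5.3, it remains to show that two elongated solutions $\mathcal K$ and $\hat{\mathcal K}$ differ by a dilation. Choose $t_i,\hat t_i\to-\infty$ at which their ratios $l/a$ agree, and define $\lambda_i$ as in Lemma 6.2. After passing to a subsequence, and exchanging the two solutions if necessary, we have $\lambda_i\to\lambda\in[1,\infty]$. Let $\hat{\mathcal K}^\infty$ denote the shrinking ball. By Lemma 5.1 it is the limit of $\hat{\mathcal K}^{\lambda'}$ as $\lambda'\to\infty$.

Fix $t,t'<0$. We apply Lemma 6.2 with $\tau=t'-t$, and flow forward for time $t-t_i$ using Lemma 6.1. This gives
$$\hat{\mathcal K}^{\lambda_i/\theta}_{t'}\preceq\mathcal K_t\preceq\hat{\mathcal K}^{\theta\lambda_i}_{t'} .$$
Let $i\to\infty$ and then $\theta\to1$. We find that one of $\mathcal K_t$ and $\hat{\mathcal K}^\lambda_{t'}$ contains the other. For $t'\ne t$, the larger body is the one with the longer lifetime. Letting $t'\to t$ from both sides gives $\mathcal K_t=\hat{\mathcal K}^\lambda_t$. Since $\mathcal K$ is not round, $\lambda<\infty$. ∎

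### 6.2. Width and flat sides

*Proof of Theorem 1.3.* Theorem 5.4 gives the convergence to $S$. It also gives $a(2t)/a(t)\to2^{\beta_1}$ and $l(2t)/l(t)\to2^{\beta_2}$. This proves the growth rates, as well as (a) and (b).

If $\alpha\le\frac1{k+1}$, then $a\to\infty$ by Theorem 1.1(a), so the solution is entire. If $\alpha>\frac1{k+1}$, the solution of Section 4.2 with $\Omega$ a centred ball and $q=1$ is invariant and elongated. By uniqueness, $\mathcal O_{m,k}$ sweeps out a round cylinder.

*The case $\alpha\le\frac1k$.* We show that $a$ is strictly decreasing. Fix $t_0$, and map $\mathcal K_{t_0}$ into $B_1^m\times B_1^k$ by $\operatorname{diag}(a,l)^{-1}$. By (2.2), the image moves with speed at least $cK^\alpha$. Let $\tau=t-t_0$, and fix $z_0\in\mathbb R^k$ with $|z_0|=2$. Over $B^k_1$ we use the outer barrier
$$|y|\le1-\phi,\qquad\phi=\exp\big(-M\tau^{-k}(10-|z-z_0|^2)\big).$$
We have $\phi_t\le9kM\tau^{-k-1}\phi$ and $\det D^2\phi\ge(M\tau^{-k})^{k+1}\phi^k$. For small $\tau$, this lower bound, $\phi$ and $|D\phi|$ are all at most $\frac12$. Since $\alpha\le\frac1k$, the barrier then has
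$$K^\alpha\ge cM^{1+1/k}\tau^{-k-1}\phi .$$
For large $M$ no first contact occurs, and $a(t)<a(t_0)$. Thus each slice is a compact subset of the swept region, and Lemma 5.1(ii) applies.

*The case $\alpha>\frac1k$.* We use a barrier with a flat side, like the "frying pan" of [CCN]. Scale so that $a(-\infty)=1$. Choose $\beta\in(\frac1{2k\alpha},\beta_2)$, and put
$$\rho=|t|^\beta,\qquad q=\frac{2k\alpha}{k\alpha-1}>2 .$$
For $0<\eta<\frac14$ consider the bodies
$$\mathcal B_t=\big\{|z|\le2\rho,\ \ |y|\le1-\eta-\tfrac14\zeta^q\big\},\qquad\zeta=(|z|/\rho-1)_+ .$$
By convexity, $\mathcal K_t$ contains $\{|z|\le2\rho,\ |y|\le a(1-2\rho/l)\}$, and $a(1-2\rho/l)\to1$ as $t\to-\infty$. So $\mathcal B_t\subset\operatorname{int}\mathcal K_t$ for very negative $t$. Also, there is $t_1$, independent of $\eta$, such that no contact occurs on $\{|z|=2\rho\}$ for $t\le t_1$.

A contact with a smooth strictly convex outer approximation must have $\zeta>0$. At such a point the barrier satisfies
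$$K^\alpha\le C\rho^{-2k\alpha}\zeta^{(q-2)k\alpha}=C|t|^{-2k\alpha\beta}\zeta^q,$$
while its inward speed is at least $c\,\zeta^{q-1}/|t|$. Since $2k\alpha\beta>1$, after decreasing $t_1$ there is no first contact for $t\le t_1$. Letting $\eta\to0$, we conclude that $\partial B_1^m\times B^k_{\rho(t)}\subset\Sigma_t$ for all $t\le t_1$. ∎

## References

[A1] B. Andrews, *Monotone quantities and unique limits for evolving convex hypersurfaces*, Internat. Math. Res. Notices (1997), no. 20.

[A2] B. Andrews, *Gauss curvature flow: the fate of the rolling stones*, Invent. Math. 138 (1999).

[A3] B. Andrews, *Motion of hypersurfaces by Gauss curvature*, Pacific J. Math. 195 (2000).

[AGN] B. Andrews, P. Guan, L. Ni, *Flow by powers of the Gauss curvature*, Adv. Math. 299 (2016).

[AMZ] B. Andrews, J. McCoy, Y. Zheng, *Contracting convex hypersurfaces by curvature*, arXiv:1104.0756.

[An] S. Angenent, *The zero set of a solution of a parabolic equation*, J. Reine Angew. Math. 390 (1988).

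[ADS] S. Angenent, P. Daskalopoulos, N. Sesum, *Uniqueness of two-convex closed ancient solutions to the mean curvature flow*, Ann. of Math. 192 (2020).

[BC+] T. Bourni, J. Clutterbuck, X. H. Nguyen, A. Stancu, G. Wei, V.-M. Wheeler, *Ancient solutions for flow by powers of the curvature in $\mathbb R^2$*, arXiv:2005.07642.

[BLT] T. Bourni, M. Langford, G. Tinaglia, *Collapsing ancient solutions of mean curvature flow*, J. Differential Geom. 119 (2021).

[BCD] S. Brendle, K. Choi, P. Daskalopoulos, *Asymptotic behavior of flows by powers of the Gaussian curvature*, Acta Math. 219 (2017).

[Ch] S. Chen, *Convex solutions to the power-of-mean curvature flow*, arXiv:1210.7363.

[CCD] B. Choi, K. Choi, P. Daskalopoulos, *Uniqueness of ancient solutions to Gauss curvature flow asymptotic to a cylinder*, arXiv:2004.11754.

[CCN] B. Choi, K. Choi, D. Noh, *Ancient Gauss curvature flows of bounded width*, arXiv:2510.05614.

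[C1] B. Chow, *Deforming convex hypersurfaces by the $n$th root of the Gaussian curvature*, J. Differential Geom. 22 (1985).

[C2] B. Chow, *On Harnack's inequality and entropy for the Gaussian curvature flow*, Comm. Pure Appl. Math. 44 (1991).

[CG] B. Chow, R. Gulliver, *Aleksandrov reflection and nonlinear evolution equations, I*, Calc. Var. Partial Differential Equations 4 (1996).

[DHS] P. Daskalopoulos, R. Hamilton, N. Sesum, *Classification of compact ancient solutions to the curve shortening flow*, J. Differential Geom. 84 (2010).

[Fi] W. J. Firey, *Shapes of worn stones*, Mathematika 21 (1974).

[GN] P. Guan, L. Ni, *Entropy and a convergence theorem for Gauss curvature flow in high dimension*, J. Eur. Math. Soc. 19 (2017).

[JW] H. Jian, X.-J. Wang, *Existence of entire solutions to the Monge–Ampère equation*, Amer. J. Math. 136 (2014).

[Ki] J. R. King, *Self-similar behaviour for the equation of fast nonlinear diffusion*, Philos. Trans. Roy. Soc. London A 343 (1993).

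[L] G. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.

[LT] J. Loftin, M.-P. Tsui, *Ancient solutions of the affine normal flow*, J. Reine Angew. Math. 621 (2008).

[S] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.

[U] J. Urbas, *Complete noncompact self-similar solutions of Gauss curvature flows. I*, Math. Ann. 311 (1998).

[W] X.-J. Wang, *Convex solutions to the mean curvature flow*, Ann. of Math. 173 (2011).
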